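\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\newcommand\RR{\mathbb R}
\newcommand\Str{\operatorname{Str}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\ind{\operatorname{ind}}
\newcommand\supp{\operatorname{supp}}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\an{\mathfrak a}
\newcommand\eps{\varepsilon}
\newcommand\lb[1]{\langle #1\rangle}
\newcommand\heat{e^{-t\Delta}}

\begin{document}
\title[The Cheeger--M\"uller theorem in arbitrary depth]{The Cheeger--M\"uller theorem for conical spaces of arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

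\begin{abstract}
We compare the Ray--Singer and Milnor metrics on a compact stratified space whose metric is locally a warped product of a stratum and a cone. The dimension and the depth are arbitrary, and no Witt, acyclicity or spectral gap condition is imposed. All piecewise flat pseudomanifolds are included. The logarithm of the ratio of the two metrics is a sum over the strata, each of which contributes its Euler characteristic times an explicit spectral invariant of its link. The proof combines the Witten deformation with a local index theorem whose remainder is $o(\sqrt t)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Cheeger--M\"uller theorem on a singular space}\label{SS:setting}
Let $X$ be a compact stratified space with a Riemannian metric on its regular part $X^\circ$. Suppose that near each point of a singular stratum $Y$ the metric has the form
\[
 g_Y+w(y)^2\,(dr^2+r^2g_L),
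\]
where the link $L=L_Y$ may itself be singular. We call $X$ a \emph{conical space}, cf.\ Definition~\ref{D:space}. Let $F=F_1\otimes F_2$, where $F_1$ is a flat bundle on $X$ with a flat metric on $\det F_1$, and $F_2$ is a unitary flat bundle on $X^\circ$. The metric on $F_1$ induces the given one on $\det F_1$ and is constant in the cone directions near each stratum.

Let $H^\bullet(X,F)$ be the $L^2$-cohomology. Its determinant line carries the Ray--Singer metric $\|\cdot\|^{RS}$ and the Milnor metric $\|\cdot\|^{\cM}$ of a Morse function $f$, cf.\ Definitions~\ref{D:RS} and~\ref{D:milnor}.

For a link $L$ of dimension $\ell$ put
\[
 b_q=\dim H^q(L,F),\qquad \alpha_q=q+\tfrac{1-\ell}2,\qquad a_q=\tfrac12+\big|q-\tfrac\ell2\big|,
\]
\[
 \eta_L(s)=\sum_q(-1)^q\sum_\lambda\Big(\alpha_q+\sqrt{\lambda+\alpha_q^2}\,\Big)^{-s},
\]
where $\lambda$ runs over the non-zero eigenvalues of $d^*d$ on $F$-valued $q$-forms on $L$. Set
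\begin{equation}\label{E:an}
 \an(L,F)=\frac12\,\eta_L'(0)+\frac12\sum_q(-1)^q\,b_q\log\frac{2^{a_q-1}\Gamma(a_q)}{\sqrt\pi}.
\end{equation}

\begin{Thm}\label{T:main}
The torsion zeta function of $X$ and the functions $\eta_L$ continue meromorphically past $s=0$ and are regular there. For every Morse function $f$,
\begin{equation}\label{E:main}
 \log\frac{\|\cdot\|^{RS}}{\|\cdot\|^{\cM}}=\sum_Y\chi_c(Y)\,\an(L_Y,F).
\end{equation}
Here $Y$ runs over the singular strata and $\chi_c$ is the Euler characteristic with compact supports.
\end{Thm}

\begin{Cor}\label{C:main}
\textup{1.} The Milnor metric does not depend on $f$.

\textup{2.} For a piecewise flat pseudomanifold, the right hand side of \eqref{E:main} is $\sum(-1)^{\dim Y}\an(L_Y,F)$, summed over the open simplices $Y\subset X\setminus X^\circ$.

\textup{3.} Suppose a link $L$ is itself an oriented conical space of odd dimension, on which $d_{\min}=d_{\max}$. Then $\an(L,F)=\frac12\log\rho^{RS}(L,F)$, where $\rho^{RS}$ is the Ray--Singer torsion.
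\end{Cor}

For the trivial line bundle, \eqref{E:an} gives $-\frac14\log2$ for a point, $-\frac12\log\vartheta$ for a circle of length $\vartheta$, and $-\frac12\log4\pi$ for the unit $2$-sphere. The first value is the boundary term of L\"uck \cite{Luck}. The other two cancel the volume of the link, which enters the Milnor metric.

\subsection{Earlier work}
For a closed manifold the sum in \eqref{E:main} is empty. The equality was then conjectured by Ray and Singer \cite{RS}, proved by Cheeger \cite{Ch1} and M\"uller \cite{Mu1}, and extended to unimodular bundles in \cite{Mu2}. Bismut and Zhang \cite{BZ1} treated all flat bundles. Burghelea, Friedlander and Kappeler \cite{BFK} and Braverman \cite{Br} read the theorem off the free term of an expansion in the Witten parameter. The last paper is our starting point.

The singular problem goes back to Cheeger's spectral theory of cones and piecewise flat spaces \cite{Ch2,Ch3} and to Dar \cite{Dar}. For isolated conical points, comparison theorems are due to Ludwig \cite{Lu1,Lu2} and to Hartmann and Spreafico \cite{HS}. Terms like $\eta_L'(0)$ already occur in Vertman's formula for a bounded cone \cite{V}. Albin, Rochon and Sher \cite{ARS} treated wedge singularities of depth one, when the space and the stratum have odd dimension and $F$ is acyclic on the links, with a spectral gap.

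In higher depth, the Witten deformation was studied in \cite{AC,JQY}, but we know of no comparison theorem. Ludwig \cite{Lu3} built a torsion from a Morse--Bott type complex and the model Witten Laplacians, and conjectured that it is the topological side of such a theorem. Theorem~\ref{T:main} has this shape, and the idea of taking the local correction from the model Witten Laplacian is hers. We use a different Morse complex and do not compare the two.

We do not reach all iterated wedge metrics. If the link metric varies along a stratum, or the link bundle has curvature, our separation of variables fails. Such metrics are allowed in \cite{ARS}, whose theorem is therefore not contained in ours. Nor do we treat the non-unimodular bundles of \cite{BZ1}.

\subsection{The sketch of the proof}
Truncating the heat integral at time $t$ gives a function $\Lambda(t)$ whose free term as $t\to0$ is $\log\|e\|^{RS}$. We deform the inner product by the weight $e^{-2Tf}$ and, as in \cite{BZ1}, use the variable $\sigma=\sqrt t\,T$. Then
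\[
 \partial_\sigma\Lambda=-t^{-1/2}\Str(f\heat).
\]
Our main estimate, Theorem~\ref{T:local}, says that this supertrace is a function of $\sigma$ alone, up to an error $O(t^\theta)$ with $\theta>1/2$. Hence the deformation changes $\Lambda$ by a multiple of $t^{-1/2}$ and a small error, and leaves the free term alone. For large $\sigma$ the function $\Lambda$ is a sum of contributions of harmonic oscillators on cones (Theorem~\ref{T:witten}), and these give \eqref{E:an}.

The estimate is proved by induction on the dimension of the cones. We replace a cone by its compact double and separate variables. Only scaling and supersymmetry are used at the vertex, so no heat kernel has to be constructed there.

\subsection{The results used in the proof}\label{SS:used}
We rely on the following known facts. The smooth Cheeger--M\"uller theorem is not among them.
\begin{itemize}
\item The Hodge decomposition and the K\"unneth formula for Hilbert complexes \cite{BL}, finite propagation speed, and first order perturbation theory of eigenvalues.
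\item Cheeger's Poincar\'e lemma \cite{Ch2}. If $d$ has closed range on $L$, then pull-back identifies $\bigoplus_{q\le\ell/2}H^q(L,F)$ with the $L^2$-cohomology of the product of a ball and the finite cone over $L$.
\item The Weitzenb\"ock formula with coefficients in a flat Hermitian bundle \cite[Ch.~IV]{BZ1}, and the heat parametrix on a closed manifold.
\end{itemize}

\section{Conical spaces and the Milnor metric}

\begin{Def}\label{D:space}
A \emph{conical space} of dimension $n$ is a locally compact metrizable space $X$ with a locally finite partition into connected manifolds (strata), a Riemannian metric $g$ on the union $X^\circ$ of the $n$-dimensional strata, and a chart at each point.

A \emph{chart} at a point $x$ of a $k$-dimensional stratum $Y$ identifies a neighborhood of $x$ with a neighborhood of $(x,o)$ in $B\times C$, preserving the strata and their smooth structures. Here $B\subset Y$ is a ball, $C$ is a cone of dimension $m=n-k$ with vertex $o$, and
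\begin{equation}\label{E:warp}
 g=g_B+w^2g_C,\qquad 0<w\in C^\infty(B).
\end{equation}

\emph{Cones} are defined by induction on $m$. For $m=0$ the cone is a point. For $m>0$ it is $([0,\infty)\times L)/(\{0\}\times L)$ with $L$ compact and $g_C=dr^2+r^2g_L$. We require that $C\setminus\{o\}$ be a conical space with dilation invariant strata, and that in each of its charts $B'\times C'$ the Euler field $\cE=r\partial_r$ satisfy one of the following conditions:
\begin{itemize}
\item[(A)] $\cE$ is a vector field on $B'$;
\item[(B)] $\cE$ is a vector field on $B'$ plus the Euler field of $C'$, and the warping function is $1$.
\end{itemize}
Finally, $B\times C$ and $B'\times C'$ yield a chart $(B\times B')\times C'$. It must agree with the given chart at the same point, up to a diffeomorphism of the first factor and an isomorphism or dilation of the second.
\end{Def}

\subsection{Examples}
Closed manifolds, manifolds with corners and product metrics, and spaces with isolated exact cone points are conical. The metric cone over any compact conical space is a cone with charts of type (A). This gives the iterated cone-edge metrics whose link bundles are locally warped products.

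Let $X$ be a finite complex of Euclidean simplices in which every simplex is a face of an $n$-simplex, and every $(n-1)$-simplex is a face of at most two. Let $X^\circ$ consist of the open $n$-simplices and the open $(n-1)$-simplices lying on two of them, and let the other open simplices be strata. This \emph{piecewise flat pseudomanifold} is conical, with charts of type (B).

\subsection{Controlled functions}
We write $(y,z)$ for a point of $B\times C$. A function, vector field or bundle metric is \emph{controlled} if near each point, in the chart at that point, it comes from $B$. The metric on $F_1$ is assumed controlled.

Controlled partitions of unity exist, by induction on $m$. Indeed, if they exist on $C\setminus\{o\}$, then there is a controlled $\psi_0:C\to[0,1]$ with small support which equals $1$ near $o$. Removing the deepest strata first, one writes any compactly supported controlled function as a finite sum of functions $\psi(y)\psi_0(z)$ supported in small charts. The function
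\[
 \rho(z)=\int_0^\infty\big(1-\psi_0(z/s)\big)\,ds
\]
is positive and controlled on $C\setminus\{o\}$, and $\cE\rho=\rho$. We put $\psi_1(z)=\psi_0(z/2)-\psi_0(z)$.

\begin{Lem}\label{L:double}
Let $C$ be a cone of dimension $m>0$ with a unitary flat bundle. There is a compact conical space $Z$, with a unitary flat bundle, which contains two copies of a neighborhood of $o$ and whose other points have cones of dimension less than $m$. It carries a vector field $\xi$ which equals $\cE$ near both vertices and which, in each chart, is a vector field on the base plus a constant multiple of the Euler field.
\end{Lem}
\begin{proof}
Near $\{\rho=1\}$ choose a controlled vector field along which $\rho$ has derivative $1$. Let $\iota$ be the reflection in $\{\rho=1\}$ along its flow lines. In each chart $\iota(y,z)=(\iota(y),z)$. Glue two copies of $\{\rho<1+\delta\}$ by $\iota$, and glue the bundles by parallel transport along the flow lines. On the overlap, use a cutoff function of $\rho$ to interpolate between $g_C$ and $\iota^*g_C$, and between $\cE$ and $\iota_*\cE$. The required forms of the metric and the field survive this interpolation.
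\end{proof}

\subsection{The $L^2$ complex}
Let $\Omega(X)$ be the complex of $F$-valued forms $u$ on $X^\circ$ with $u,du\in L^2$. Thus $d=d_{\max}$, on $X$ as well as on cones and links. By Lemma~\ref{L:basic} below, the Laplacian of each link has discrete spectrum.

For a point $p$ with link $L$, let $\cH_p$ be the space of harmonic forms of degree $q\le\ell/2$ on $L$, with the $L^2$ metric. For $p\in X^\circ$ let $\cH_p=F_p$. We regard elements of $\cH_p$ as closed forms in the chart at $p$. For a graded space $V$ we put $\det V=\bigotimes_q(\det V^q)^{(-1)^q}$.

\begin{Def}\label{D:morse}
A controlled function $f$ on a compact $X$ is a \emph{Morse function} if there are finitely many \emph{critical points} $p$, with distinct values $f(p)$ and disjoint charts, in which
\[
 f=f(p)+Q(y)+h(z),\qquad Q=\tfrac12\big(|y_+|^2-|y_-|^2\big).
\]
Here $h\ge0$ is controlled, $\{h=0\}$ is a compact neighborhood of $o$ inside the chart, and $\cE h>0$ where $h>0$. Outside the \emph{plateaus} $\{y=0,\ h=0\}$, the differential of $f$ along the strata must not vanish. The index $\ind p$ is the number of variables $y_-$.
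\end{Def}

Such functions exist. Suppose that $f$ has been put in this form at all points of the strata of dimension less than $k$. Since $f$ is controlled, its remaining critical set on the $k$-dimensional strata is compact. A small controlled perturbation, supported near this set, makes these critical points non-degenerate with distinct values. At each of them apply the Morse lemma and add a cutoff of $h_0(\rho(z))$, where $h_0=0$ on a short interval $[0,\delta]$ and $h_0'>0$ beyond it. This last change affects only higher strata, so we can proceed to $k+1$.

\subsection{The Morse filtration}\label{SS:filt}
Let $\Omega_a\subset\Omega(X)$ consist of the forms supported in $\{f>a\}$. Fix a small $\delta>0$. At a critical point $p$ choose a top degree form $\mu$ in $y_-$ with integral $1$, supported in $\{|y_-|^2\le\delta\}$. Choose a controlled function $\psi(y_+,z)$ equal to $1$ where $\frac12|y_+|^2+h\le2\delta$ and to $0$ where $\frac12|y_+|^2+h\ge3\delta$.

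\begin{Lem}\label{L:handle}
If $[a,b]$ contains no critical value, then $\Omega_b\subset\Omega_a$ is a quasi-isomorphism. The map $\omega\mapsto\mu\wedge\psi\omega$ is an isomorphism
\[
 \cH_p[-\ind p]\longrightarrow H^\bullet\big(\Omega_{f(p)-\delta}/\Omega_{f(p)+\delta}\big).
\]
Moreover, $\sum_{p\in Y}(-1)^{\ind p}=\chi_c(Y)$ for each stratum $Y$.
\end{Lem}
\begin{proof}
Patch $\nabla Q+\cE$ near the plateaus with controlled fields elsewhere, to get a field along which $f$ strictly increases outside the plateaus. Its flow is bi-Lipschitz and preserves the strata. It acts on $\Omega(X)$ by maps homotopic to the identity, and pushing forward preserves each $\Omega_a$. This proves the first claim.

After a long time, the part of the support of a form in $\Omega_{f(p)-\delta}$ lying in $\{f\le f(p)+\delta\}$ is close to the star-shaped set $\{y_-=0,\ \frac12|y_+|^2+h\le\delta\}$. The Thom isomorphism in $y_-$ and the Poincar\'e lemma in $(y_+,z)$ then give the second claim.

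Apply the same argument to the compactly supported cohomology of $Y$. A point $p\in Y$ contributes $\RR[-\ind p]$. For $p\notin Y$, the star-shaped set meets $Y$ in a product with a half-open interval, which contributes nothing.
\end{proof}

The long exact sequences of the filtration now give an isomorphism
\begin{equation}\label{E:det}
 \det H^\bullet(X,F)\simeq\bigotimes_p(\det\cH_p)^{(-1)^{\ind p}}.
\end{equation}

\begin{Def}\label{D:milnor}
The \emph{Milnor metric} is the metric on $\det H^\bullet(X,F)$ which makes \eqref{E:det} an isometry.
\end{Def}

On a closed manifold this is the metric of the Thom--Smale complex, since integration over the cells is a filtered quasi-isomorphism.

\section{The Ray--Singer metric}

\subsection{Notations}
A \emph{weight} $\varphi$ multiplies the volume in the $L^2$ inner product by $e^{-2\varphi}$. We put $D=d+d^*$ and $\Delta=D^2$ for the weighted inner product; $\Delta$ is conjugate to the Witten Laplacian. The operator $N$ multiplies $q$-forms on an $n$-dimensional space by $q-n/2$.

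A \emph{model} is a product $\RR^k\times C$ with the weight $T(\mathrm{const}+Q+\eps r^2/2)$, where $T,\eps>0$. Throughout, $0<t\le1$ and $\lb\sigma=1+|\sigma|$. The letter $K$ denotes some exponent, and $J$ an arbitrarily large one.

The following separation of variables is that of \cite{Ch3,AC}.

\begin{Lem}\label{L:cone}
Suppose the Laplacian of $L$ has discrete spectrum, and give $C$ the weight $Tr^2/2$. Then $\ker\Delta=\cH_o$, and for $\omega\in\cH_o$ of degree $q$,
\begin{equation}\label{E:norm}
 \|\omega\|^2=\tfrac12\,\Gamma(a_q)\,T^{\,q-m/2}\,\|\omega\|_L^2 .
\end{equation}
The non-zero eigenvalues of $d^*d$ on $C$ are the following, with $j=0,1,\dots$.

A coexact eigenform of degree $q$ on $L$ with eigenvalue $\lambda$ gives $2T(\nu+2j)$ in degree $q$ and $2T(\nu+2j+2)$ in degree $q+1$, where $\nu=\alpha_q+\sqrt{\lambda+\alpha_q^2}$.

A harmonic form of degree $q$ on $L$ gives $4T(j+\max(1,\alpha_q))$ in degree $q$.
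\end{Lem}
\begin{proof}
The complex splits according to the Hodge decomposition on $L$. Put $\alpha=\alpha_q$. A coexact $\omega$ generates the subcomplex spanned, over functions of $r$, by $\omega$, $d\omega$, $dr\wedge\omega$ and $dr\wedge d\omega$. We have
\[
 \|d(a\omega)\|^2=\int_0^\infty\big(|a'|^2+\lambda r^{-2}|a|^2\big)\,r^{1-2\alpha}e^{-Tr^2}dr .
\]
Since $\lambda>0$, compactly supported functions form a core. The eigenfunctions are $r^\nu$ times Laguerre polynomials in $Tr^2$, with eigenvalues $2T(\nu+2j)$.

For $u=b\,dr\wedge d\omega$, the substitution $b=r^{1+2\alpha}e^{Tr^2}a$ turns $\|d^*u\|^2$ into the same expression with $(-\alpha,-T)$ in place of $(\alpha,T)$. The eigenfunctions are $r^{\nu-2\alpha}e^{-Tr^2}$ times Laguerre polynomials, with eigenvalues $2T(\nu+2j+2)$. A closed form of the middle degree equals $d(a\omega)$ for some $a$. Cutting $a$ off at infinity shows that it lies in the closure of the range of $d$. So this subcomplex has no harmonic forms.

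A harmonic $\omega$ generates the subcomplex $a\omega\mapsto a'dr\wedge\omega$, with no boundary condition on $a$. If $\alpha<1$, that is $q\le\ell/2$, the eigenfunctions are Laguerre polynomials in $Tr^2$, with eigenvalues $4Tj$. If $\alpha\ge1$, they are $r^{2\alpha}$ times such polynomials, with eigenvalues $4T(j+\alpha)$. A coclosed form $b\,dr\wedge\omega$ has $b=\mathrm{const}\cdot r^{2\alpha-1}e^{Tr^2}$, which is not square integrable unless it vanishes.
\end{proof}

\begin{Lem}\label{L:basic}
Consider the weight $Tf$, $T\ge0$, with $f$ locally Lipschitz. Let $A$ be a bounded bundle endomorphism with compact support.

\textup{(a)} On a compact conical space or a link, the spectrum of $\Delta$ is discrete, and $O((1+\mu+T^2)^K)$ eigenvalues lie below $\mu$.

\textup{(b)} $\Str(A\heat)=O((t^{-1}+T^2)^K)$. Modulo $O(t^J(1+T)^K)$, this supertrace depends only on the data near $\supp A$.

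\textup{(c)} Let the space be compact or a model. Suppose that in each chart the $y$-derivatives of $f$ are continuous, and that the differential of $f$ along the strata does not vanish on $\supp A$. Then $\Str(A\heat)=O(t^{-K}\sigma^{-J})$ for $\sigma=\sqrt t\,T\ge1$.

In \textup{(b)} and \textup{(c)} the exponent $K$ is independent of $J$.
\end{Lem}
\begin{proof}
(a) Compare \cite[Th.~1.1]{AC}. Up to conjugation, the weight changes $D$ by a term of norm $O(T)$, so let $T=0$. We prove the following by induction on $m$. Fix a compact set whose points have cones of dimension at most $m$. Then any space of forms supported in it, on which $\|Du\|^2\le\mu\|u\|^2$, has dimension $O((1+\mu)^K)$.

Let $C$ have dimension $m$. Apply the induction hypothesis to the forms $a(r)\omega$ with a fixed bump function $a$. This gives (a) for $L$, and by Lemma~\ref{L:cone} for the product of a torus and $C$ with the weight $r^2/2$. The bound persists for any uniformly equivalent inner product, since the eigenvalues of $d^*d$ change by bounded factors. Each small chart embeds in such a space. A partition of unity and the min-max principle complete the step.

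(b) Lipschitz functions preserve the domain of $D$, so $e^{isD}$ propagates with unit speed. Write $e^{-tx^2}=h_1(x)+h_2(x)$ with $|h_2|\le c_Jt^Jh_0$. We can arrange that $h_0$ is comparable to a fixed large negative power of $1+x^2$, and that $h_0$ and $h_1$ have Fourier transforms supported near $0$. The localized traces of $h_0(D)$ and $h_1(D)$ depend only on nearby data. They may be estimated in the spaces used in (a).

(c) Near a point of $\supp A$ choose coordinates such that $\xi=\partial/\partial y_1$ satisfies $\xi f\ge c>0$. For $u$ supported there,
\[
 \operatorname{Re}\big(\lb{\iota_\xi u,d^*u}+\lb{\iota_\xi du,u}\big)=T\lb{(\xi f)u,u}+O(\|u\|^2).
\]
For $u$ smooth in $y$, this is Cartan's formula and an integration by parts. In general, mollify in $y$ and use Friedrichs' lemma. A partition of unity gives, for large $T$,
\begin{equation}\label{E:barrier}
 \|Du\|\ge cT\|u\|\qquad\text{for $u$ supported near $\supp A$}.
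\end{equation}
Let $P$ be the spectral projection onto $|D|\le cT/2$. For nested cutoff functions $\phi_j$ near $\supp A$, \eqref{E:barrier} gives $\|\phi_jP\|\le c_jT^{-1}\|\phi_{j+1}P\|$. Hence $\|AP\|=O(T^{-J})$, while $P$ has rank $O(T^K)$. The rest of the spectrum contributes $O(e^{-c'\sigma^2}\Tr e^{-t\Delta/2})$.
\end{proof}

On a cone or a model, dilation relates the supertrace of $A(\cdot/R)$ at $(t,\sigma)$ to that of $A$ at $(t/R^2,\sigma R)$. Summing over dyadic annuli extends (c) to endomorphisms of polynomial growth on a model which vanish near the origin.

\begin{Def}\label{D:RS}
On a compact space or a model, put $\tau(t)=\Str(N\heat)$ and $\tau_\infty=\lim_{t\to\infty}\tau(t)$. The \emph{torsion zeta function} is
\[
 \zeta(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}(\tau(t)-\tau_\infty)\,dt .
\]
If it is regular at $0$, we put $\rho^{RS}=e^{-\zeta'(0)/2}$. The \emph{Ray--Singer metric} is $\|e\|^{RS}=\rho^{RS}|e|$, where $|e|$ is the $L^2$ norm of $e\in\det H^\bullet$, defined by harmonic forms.
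\end{Def}

\subsection{The truncated metric}
Fix $e\ne0$ and let $\gamma$ be Euler's constant. Put
\[
 \Lambda(t)=\log|e|+\tfrac12\tau_\infty(\log t+\gamma)-\tfrac12\int_t^\infty(\tau(s)-\tau_\infty)\frac{ds}s .
\]
Then $t\partial_t\Lambda=\tau/2$. Suppose that $\tau(t)=at^{-\beta}+O(t^\delta)$ with $\beta,\delta>0$. Then $\zeta$ is regular at $0$, $\zeta(0)=-\tau_\infty$, and
\begin{equation}\label{E:free}
 \Lambda(t)=\log\|e\|^{RS}-\frac a{2\beta}\,t^{-\beta}+O(t^\delta).
\end{equation}

Let the inner product vary in a $C^1$ family, with derivative $\lb{\Theta\,\cdot,\cdot}$ and $\Theta$ bounded. The derivative of $\log|e|$ is half the supertrace of $\Theta$ on harmonic forms. Let $u$ be a unit eigenform of $d^*d$ with eigenvalue $\lambda>0$, and let $v=du/\sqrt\lambda$. Then $\dot\lambda/\lambda=\lb{\Theta v,v}-\lb{\Theta u,u}$, in the sense of traces if $\lambda$ is multiple. Summing over the eigenvalues gives
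\begin{equation}\label{E:var}
 \dot\Lambda(t)=\tfrac12\Str(\Theta\heat).
\end{equation}
For the weight $Tf$ this reads $\partial_T\Lambda=-\Str(f\heat)$.

The same computation applies to the models, although $f$ is unbounded there: their explicit eigenforms are smooth in $T$ and stay in the domain for nearby $T$. We identify the cohomology of a model with $\cH_o[-\ind]$ by integration over $y_-$.

On $C$ with the weight $Tr^2/2$, Lemma~\ref{L:cone} shows that $\Lambda$ and $\tau$ depend only on $tT$. So $T\partial_T\Lambda=t\partial_t\Lambda$, that is,
\begin{equation}\label{E:virial}
 \tau=-T\Str(r^2\heat).
\end{equation}

\section{The Witten deformation}\label{S:witten}

\subsection{A simplifying assumption}\label{SS:ass}
Let $f$ be a Morse function on a compact $X$. In this section we assume that each plateau has a neighborhood $U_p$ on which $g=|dy|^2+g_C$ and the metric on $F_1$ is flat. The assumption is removed in Subsection~\ref{SS:proof}.

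Put $f_2=\sum_p\psi_pr^2/2$, where $\psi_p$ is controlled, supported in the chart at $p$, and equal to $1$ on $U_p$. Fix $\eps>0$ so small that, for $0\le s\le\eps$, the function $f+sf_2$ has non-zero differential along the strata outside the plateaus. On $U_p$ this is automatic, as one sees by differentiating along $\nabla Q+\cE$.

The differential of $\tilde f=f+\eps f_2$ vanishes only at the points $p$. Near $p$, the space $X$ with the weight $T\tilde f$ agrees with the model $M_p$ with the weight $T(f(p)+Q+\eps r^2/2)$.

Choose unit vectors $e_p\in(\det\cH_p)^{(-1)^{\ind p}}$, and let $e$ correspond to $\bigotimes e_p$ under \eqref{E:det}. Then $\|e\|^{\cM}=1$. Denote the truncated metrics of $e$ and $e_p$ by $\Lambda_X(t,T)$ and $\Lambda_p(t,T)$.

\begin{Thm}\label{T:witten}
Fix $\kappa>0$. For $t^{-1/2-\kappa}\le T\le t^{-3/2}$,
\[
 \Lambda_X(t,T)=\sum_p\Lambda_p(t,T)+O(t^\infty).
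\]
\end{Thm}
\begin{proof}
By \eqref{E:var} and Lemma~\ref{L:basic}(b),(c), the $T$-derivatives of the two sides agree modulo $O(t^\infty)$. So we may take $T=t^{-3/2}$. The argument below is a filtered version of the comparison in \cite[\S6]{BZ2}, and needs no transversality.

\emph{The spectral gap.} The first non-zero eigenvalue of each model is a positive multiple of $T$. By \eqref{E:barrier} and a partition of unity, $\Delta$ has at most $\sum\dim\cH_p$ eigenvalues below $cT$. Cutting off the harmonic forms of the models gives that many forms $u$ with $\|Du\|\le e^{-cT}\|u\|$. Hence the spectrum lies in $[0,e^{-cT}]\cup[cT,\infty)$. The cut off forms are exponentially close, relative to their norms, to the subcomplex $E_{sm}$ of small eigenvalues.

We have $\int_t^\infty e^{-s\lambda}ds/s=-\log(t\lambda)-\gamma+O(t\lambda)$. Therefore
\[
 \Lambda_X=\log\|e\|_{\det E_{sm}}+\tfrac12(\log t+\gamma)\Str\big(N|_{E_{sm}}\big)+O(t^\infty),
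\]
where we use the canonical isomorphism $\det H^\bullet\simeq\det E_{sm}$. The same holds for each model, with its kernel in place of $E_{sm}$. It remains to show that
\begin{equation}\label{E:small}
 \log\|e\|_{\det E_{sm}}=\sum_p\log|e_p|+O(e^{-cT}).
\end{equation}

\emph{A finite subcomplex.} Take $\delta$ small in Subsection~\ref{SS:filt}, and let $\omega$ run over an orthonormal basis of $\cH_p$. By Lemma~\ref{L:handle} and descending induction on $f(p)$, we can choose
\[
 v_{p,\omega}\in\mu\wedge\psi\omega+\Omega_{f(p)+\delta}
\]
so that $dv_{p,\omega}$ is a combination of the $v_{p',\omega'}$ with $f(p')>f(p)$. These forms span a subcomplex $V$, independent of $T$, whose inclusion is a filtered quasi-isomorphism. It therefore computes \eqref{E:det}.

Let $\mu_T$ be a cutoff of $e^{-T|y_-|^2}dy_-$, supported in $\{|y_-|^2\le\delta\}$ and normalized to have integral $1$. Write $\mu_T-\mu=d\beta_T$, with $\beta_T$ supported in the same ball and polynomially bounded in $T$. Define $Sv_{p,\omega}=\beta_T\wedge\psi\omega$. The chain map $j_T=1+dS+Sd:V\to\Omega(X)$ is homotopic to the inclusion, and
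\[
 j_Tv_{p,\omega}-\mu_T\wedge\psi\omega\in\Omega_{f(p)+\delta}.
\]
This difference is polynomially bounded in the unweighted norm. Since $\tilde f\ge f$, its weighted norm is $O(T^Ke^{-T(f(p)+\delta)})$. The harmonic form of $M_p$ corresponding to $\omega$ has norm $e^{-Tf(p)}$ times a constant and a power of $T$. Its cutoff is exponentially close to $\mu_T\wedge\psi\omega$, relative to this norm.

Divide each $v_{p,\omega}$ by that norm. Then $j_T$, followed by the projection onto $E_{sm}$, is an isomorphism of complexes which takes this basis to one that is orthonormal up to $O(e^{-cT})$. It induces the identity on cohomology, and \eqref{E:small} follows.
\end{proof}

\section{The local index theorem}

\subsection{Insertions}
For a covector $v$ put $c(v)=v\wedge-\iota_v$ and $\hat c(v)=v\wedge+\iota_v$. On a smooth manifold $N=\frac12\sum c(e_a)\hat c(e_a)$.

An \emph{insertion of order $j$} is a bundle endomorphism which, near each point and in the chart at that point, is a sum of terms $a(y)N_C^i$ with $0\le i\le j$. Here $a$ is a smooth function on $B$ times a product of $j-i$ factors $c(v)\hat c(v')$, with $v,v'$ one-forms on $B$. For $j=1$ we also admit traceless endomorphisms of $F_1$ depending only on $y$.

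Controlled functions have order $0$, and $N^j$ has order $j$. A variation of $g_B$ and $w$ in \eqref{E:warp} gives an operator $\Theta$ of order $1$. So does a controlled variation of the metric on $F_1$ with fixed determinant.

\begin{Thm}\label{T:local}
Let $f=(f^1,\dots,f^d)$ be controlled functions on a conical space, and take the weight $t^{-1/2}\sigma\cdot f$, $\sigma\in\RR^d$. Let $A$ be a compactly supported insertion of order $j$. There is a function $I(\sigma)$ such that, for every $\theta<1$,
\begin{equation}\label{E:local}
 \Str(A\heat)=t^{-j/2}\big(I(\sigma)+O(t^\theta\lb\sigma^K)\big).
\end{equation}
The estimate is uniform over compact smooth families of data with fixed charts and cones.
\end{Thm}

Taking $t=1$ and using Lemma~\ref{L:basic}(b), one sees that $I$ is then polynomially bounded. We prove the theorem after two lemmas. The first is Patodi's counting argument \cite{P}, carried one order further; compare \cite[Ch.~XIII]{BZ1}.

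\begin{Lem}\label{L:smooth}
Let $B$ be a closed $k$-manifold carrying $F_1$ and $f$. Let $M$ be either $B$, or $B\times\RR$ with the metric $g_B+w^2ds^2$, and put $n=\dim M$. In the second case restrict $\Delta$ to the Fourier mode $e^{\sqrt{-1}\sqrt\lambda\,s}$, $\lambda\ge0$, and put $x=t\lambda$. In the first case put $x=0$. If $A=a(y)N_\RR^i$ has order $j$ \textup(with $i=0$ in the first case\textup), then for every $J$
\begin{multline*}
 t^{(j+k-n)/2}\Str(A\heat)=\sum_{0\le l<J}t^{l/2}\int_Bp_l(y,\sigma,x)\,e^{-|\sigma\cdot df|^2-x/w^2}dy\\
 +O\big(t^{J/2}\lb\sigma^{K_J}(1+x)^{-J}\big),
\end{multline*}
where the $p_l$ are polynomials in $(\sigma,x)$, and $p_1=0$.
\end{Lem}
\begin{proof}
Conjugate away the weight. Use local orthonormal frames of $TM$ and of $F_1$, the latter with parallel determinant. Put $y=y_0+\sqrt t\,v$ and $\xi=\sqrt{t\lambda}$. Taylor expansion gives $t\Delta\sim\sum t^{l/2}P_l$, where $P_0$ is the constant coefficient Laplacian in $v$ plus the scalar $|\sigma\cdot df|^2+\xi^2/w^2$ at $y_0$. We say that the monomials of $P_l$ have weight $l$.

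The parametrix construction expands the density of the supertrace as $t^{-k/2}\sum t^{l/2}\kappa_l$. Here $\kappa_l$ is a sum of Gaussian integrals of $A$ times products of monomials of total weight $l$. The remainder is polynomial in $\sigma$ and rapidly decreasing in $x$, by Duhamel's formula and the bound $\Delta\ge\lambda/\max w^2$. That bound holds for every weight, because contraction with $\partial_s$ gives a contracting homotopy. The reflection $s\mapsto-s$ shows that $\kappa_l$ is even in $\xi$. We must show that $\kappa_l=0$ for $l<n-j$ and for $l=n-j+1$.

By the Weitzenb\"ock formula, $\Delta$ is built from the Levi-Civita connection (terms $cc$ and $\hat c\hat c$), its curvature ($cc\hat c\hat c$), the Hessian of the weight ($c\hat c$), scalars, and terms involving $F_1$. A monomial of weight $l$ not involving $F_1$ has Clifford degree at most $2l$. Its degree in $(v,\partial_v,\xi)$ is congruent modulo $2$ to $l$ plus the number of $\hat c$'s in it.

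The terms involving $F_1$ contain the unitary connection form or the form $\omega^F=(g^{F_1})^{-1}\nabla g^{F_1}$, both of which are traceless. Those of weight $1$ are linear in these forms and have Clifford degree $0$. Those of weight $2$ and Clifford degree $2$ are linear in them or in $\nabla\omega^F$, or are commutators. So such a monomial of weight $l$ has Clifford degree at most $2l-2$, and it is traceless on $F_1$ when equality holds.

The supertrace vanishes on Clifford monomials other than the product of all $2n$ generators. Since $A$ has Clifford degree at most $2j$, we get $\kappa_l=0$ for $l<n-j$.

Let $l=n-j+1$. A contributing product contains at most one monomial involving $F_1$. If there is one, it is traceless, and the product contributes zero. If there is none, the number of $\hat c$'s in the product is congruent to $n-j$, so its degree in $(v,\partial_v,\xi)$ is odd. Terms odd in $(v,\partial_v)$ integrate to zero, and terms odd in $\xi$ cancel.

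Finally, let $A$ be a traceless endomorphism of $F_1$. It has Clifford degree $0$, so $\kappa_l=0$ for $l<n$. No monomial involving $F_1$ contributes to $\kappa_n$, so $\kappa_n=0$ too.
\end{proof}

\begin{Lem}\label{L:warp}
Let $Z$ be a compact conical space of dimension $m$ with a unitary flat bundle. Suppose that, for all $j\ge0$ and $\theta<1$,
\begin{equation}\label{E:moments}
 \Str\big(N^je^{-t\Delta_Z}\big)=t^{-j/2}\big(\mathrm{const}+O(t^\theta)\big).
\end{equation}
Let $B$ be closed and give $B\times Z$ the metric $g_B+w^2g_Z$. Then \eqref{E:local} holds for $f=f(y)$ and $A=a(y)N_Z^i$.
\end{Lem}
\begin{proof}
Decompose the complex by the Hodge decomposition on $Z$. Forms of degree $q$ on $Z$ carry the factor $w^{m-2q}$ in the inner product. Let $S(x)$ be the supertrace of $a\heat$ on $B$ when $x\log w$ is added to the weight. A harmonic $q$-form on $Z$ contributes $(-1)^qx^iS(x)$, with $x=q-m/2$.

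Let $\omega$ be a coexact eigenform of degree $q$ with eigenvalue $\lambda$, and put $\alpha=q+(1-m)/2$. The pair $(\omega,d\omega)$ generates a copy of the mode $\lambda$ on $B\times\RR$, with $\alpha\log w$ added to the weight. On it $N_Z=\alpha+N_\RR$. The pair is counted with the sign $(-1)^q$.

A pair with $\lambda=0$ would contribute the difference of $x^iS(x)$ at $x=\alpha-\frac12$ and at $x=\alpha+\frac12$. Add finitely many such pairs, with rational multiplicities. In this way we can replace the harmonic contribution by $\chi(Z)$ times the mean of $x^iS(x)$ over $x=\pm\delta$, where $\delta=0$ for even $m$ and $\delta=\frac12$ for odd $m$. By Lemma~\ref{L:smooth}, applied with the extra function $\log w$ and parameter $\sqrt t\,x$, this mean satisfies \eqref{E:local}. Indeed, the term of relative order $\sqrt t$ is odd in $x$.

Let $\sum'$ denote the signed sum over all pairs, including the added ones. For a polynomial $P$,
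\[
 \Str\big(P(N)e^{-t\Delta_Z}\big)={\sum}'\big[P(\alpha-\tfrac12)-P(\alpha+\tfrac12)\big]e^{-t\lambda}+\chi(Z)\,\frac{P(\delta)+P(-\delta)}2 .
\]
Choose $P$ of degree $l+1$, and of the parity of $l+1$, so that the bracket is $\alpha^l$. Then \eqref{E:moments} gives the case $b=0$ of
\begin{equation}\label{E:alpha}
 {\sum}'(\sqrt t\,\alpha)^l(t\lambda)^be^{-t\lambda}=t^{-1/2}\big(\mathrm{const}+O(t^\theta)\big).
\end{equation}
All derivatives of the remainder in $\log t$ are $O(t^{-K})$, with a single $K$, by Lemma~\ref{L:basic}(a). The Landau--Kolmogorov inequality therefore allows us to differentiate, with an arbitrarily small loss in $\theta$. This proves \eqref{E:alpha} for all $b$. It holds also with $e^{-t\lambda/w^2}$, uniformly in $y$.

Expand $(\alpha+N_\RR)^i$, apply Lemma~\ref{L:smooth}, and use Taylor's formula in the parameter $\sqrt t\,\alpha$. The contribution of a pair becomes a finite sum of integrals over $B$ of terms
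\[
 t^{(1-j)/2}\;t^{l'/2}\,(\sqrt t\,\alpha)^l\,(t\lambda)^b\,e^{-t\lambda/w^2},\qquad l'\ne1,
\]
with coefficients that depend on $(y,\sigma)$ and are polynomially bounded in $\sigma$. For large $J$ the remainders have negligible sum, by Lemma~\ref{L:basic}(a). Now \eqref{E:alpha} gives \eqref{E:local}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:local}}
We use induction on the largest dimension $m$ of a cone at a point of $\supp A$. By a partition of unity we may assume that $A=\psi_0(z)a(y)N_C^i$ is supported in a small chart, in which $f=f(y)$. By Lemma~\ref{L:basic}(b) we may replace $B$ by a torus. The case $m=0$ is then Lemma~\ref{L:smooth}.

Let $m>0$ and replace $C$ by its double $Z$. Let $\psi_0'$ be the copy of $\psi_0$ at the second vertex. The two copies give the same supertrace, up to a negligible error. The induction hypothesis applies to $(1-\psi_0-\psi_0')aN_Z^i$. So it suffices to treat $aN_Z^i$, and by Lemma~\ref{L:warp} it suffices to prove \eqref{E:moments}.

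For $j=0$ the supertrace is the constant $\chi(Z)$.

For $j=1$, pull the inner product back by the flow of the field $\xi$ of Lemma~\ref{L:double}. This does not change $\Lambda$, so $\Str(\Theta\heat)=0$ by \eqref{E:var}. The form of $\xi$ in the charts shows that $\Theta$ is an insertion of order $1$. Near the vertices the flow is a dilation, so $\Theta=-2N$ there. The induction hypothesis applies to $\Theta+2N$ and gives \eqref{E:moments}.

For $j\ge2$ it is enough to treat $\psi_0N^j$ on $C$, without weight. Let $R_*$ be the power of $2$ in $[\sqrt t,2\sqrt t)$. Then
\begin{equation}\label{E:dyadic}
 \psi_0=\psi_0(\cdot/R_*)+\sum_{R_*\le R<1}\psi_1(\cdot/R),
\end{equation}
where $R$ runs over powers of $2$. By scaling, the first term contributes $O(1)$. By scaling and the induction hypothesis, the others contribute
\[
 t^{-j/2}\sum_{R_*\le R<1}R^j\big(I+O(t^\theta R^{-2\theta})\big).
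\]
Since $j\ge2>2\theta$, the total is $t^{-j/2}(\mathrm{const}+O(t^\theta))$. \hfill$\square$

\medskip
The function $r^2$ need not be controlled, so it requires a separate statement.

\begin{Prop}\label{P:gauss}
Let $h,\psi$ be controlled functions on a cone $C$, with $\psi$ compactly supported. Take the weight $t^{-1/2}(\sigma_1h+\sigma_2r^2/2)$, $\sigma_2>0$. For $b\in\{0,1\}$ and every $\theta<1$,
\begin{equation}\label{E:gauss}
 \Str(\psi r^{2b}\heat)=I(\sigma)+O(t^\theta\lb\sigma^K).
\end{equation}
For the weight $Tr^2/2$ we have, as $tT\to0$,
\begin{equation}\label{E:taucone}
 \tau=\mathrm{const}\cdot(tT)^{-1}+O\big((tT)^{1/2}\big).
\end{equation}
\end{Prop}
\begin{proof}
We use induction on $\dim C$. First let $\psi$ vanish near $o$. We may assume that it is a product supported in a chart $B'\times C'$. Note that $r^2=|\cE|^2$. In a chart of type (A) this function is controlled, and Theorem~\ref{T:local} applies. In a chart of type (B) it is a function on $B'$ plus the squared radius of $C'$, and the heat operator is a tensor product. We apply Theorem~\ref{T:local} on $B'$ and the induction hypothesis on $C'$.

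Since $h$ and $\psi$ are constant near $o$, it remains to treat $h=0$, $\psi=\psi_0$. Write $\sigma=\sigma_2$, and let $I_b$ be the main term for $\psi_1r^{2b}$. For $\sigma\ge1$ this supertrace is also $O(t^{-K}\sigma^{-J})$, by Lemma~\ref{L:basic}(c). Taking $t$ to be a large negative power of $\sigma$ shows that $I_b$ decreases rapidly. A weighted geometric mean of the two bounds then improves the error to $O(t^\theta\lb\sigma^{-2})$, for every $\theta<1$. By scaling, for $R^2\ge t$,
\begin{equation}\label{E:annulus}
 \Str\big(\psi_1(\cdot/R)\,r^{2b}\heat\big)=R^{2b}\Big(I_b(\sigma R)+O\big(t^\theta R^{-2\theta}\lb{\sigma R}^{-2}\big)\Big).
\end{equation}

For $b=0$, use $\psi_0=1-\sum_{R\ge1}\psi_1(\cdot/R)$. The supertrace of $\heat$ is constant, and the errors in \eqref{E:annulus} add up to $O(t^\theta)$.

For $b=1$, use \eqref{E:dyadic}. The first term contributes $O(t\lb\sigma^K)$, and the errors again add up to $O(t^\theta)$. The sum of $R^2I_1(\sigma R)$ may be extended to all $R<1$ at the cost of $O(t)$. This proves \eqref{E:gauss}.

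Finally, let $\sigma=1$, so that $T=t^{-1/2}$ and $tT=\sqrt t$. Adding \eqref{E:annulus} over $R\ge1$ to \eqref{E:gauss} gives $\Str(r^2\heat)=\mathrm{const}+O(t^{3/4})$. Since $\tau$ depends only on $tT$, \eqref{E:taucone} follows from \eqref{E:virial}.
\end{proof}

\section{Proof of the Cheeger--M\"uller theorem}

By Theorem~\ref{T:local} with $A=N$ and $\sigma=0$, on a compact $X$ we have $\tau(t)=at^{-1/2}+O(t^{1/4})$. Hence the Ray--Singer metric is defined and \eqref{E:free} holds. We next compute the models. Put $\an_p=\an(L,F)$ if $p$ has link $L$, and $\an_p=0$ if $p\in X^\circ$.

\begin{Lem}\label{L:model}
Each $\eta_L$ is regular at $0$. There are constants $c_p,c_p'$ such that, for $tT\le1$,
\[
 \Lambda_p(t,T)=(-1)^{\ind p}\an_p+\frac{c_p}{tT}+c_p'T+O\big((tT)^{1/2}\big).
\]
\end{Lem}
\begin{proof}
Give $C$ the weight $r^2/2$. The two series of eigenvalues attached to a coexact form in Lemma~\ref{L:cone} cancel in $\zeta$, except for the lowest eigenvalue. Hence
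\[
 -2^s\zeta(s)=\eta_L(s)+2^{-s}\sum_q(-1)^qb_q\,\zeta_H\big(s,\max(1,\alpha_q)\big),
\]
where $\zeta_H$ is the Hurwitz function. By \eqref{E:taucone}, $\zeta$ is regular at $0$, and so is $\eta_L$. Also
\[
 \zeta(0)=-\tau_\infty=\sum_{q\le\ell/2}(-1)^qa_qb_q .
\]
Recall that $\zeta_H(0,\beta)=\frac12-\beta$ and $\zeta_H'(0,\beta)=\log(\Gamma(\beta)/\sqrt{2\pi})$. Let $e$ be a unit vector of $\det\cH_o$ for the metric of the link. By \eqref{E:norm}, $2\log\|e\|^{RS}$ equals $\eta_L'(0)$ plus a combination of the numbers $(-1)^qb_q$. For $q\le\ell/2$ the coefficient is
\[
 \log\tfrac{\Gamma(a_q)}2+a_q\log2+\tfrac12\log2-\tfrac12\log2\pi .
\]
For $q>\ell/2$ we have $\alpha_q=a_q$, and the coefficient is
\[
 \log\Gamma(a_q)+(a_q-\tfrac12)\log2-\tfrac12\log2\pi .
\]
Both equal $\log(2^{a_q-1}\Gamma(a_q)/\sqrt\pi)$. Thus $\log\|e\|^{RS}=\an(L,F)$.

On $\RR$ with the weight $\pm Ty^2/2$, we have $\tau=-\frac12\coth(tT)$ and $\rho^{RS}=(T/\pi)^{1/4}$. The generator of $\det H^\bullet$, given by the function $1$ or by the Gaussian form of integral $1$, has $L^2$ norm $(\pi/T)^{1/4}$. So its Ray--Singer norm is $1$.

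On a product, $\Lambda=\chi(M')\Lambda_M+\chi(M)\Lambda_{M'}$. The constant $Tf(p)$ in the weight adds a multiple of $T$. The lemma now follows from \eqref{E:free} and \eqref{E:taucone}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}\label{SS:proof}
Let $\|e\|^{\cM}=1$. Fix a small $\kappa>0$. For small $t_0$ put $\sigma_1=t_0^{-\kappa}$, and let $t\in\{t_0,4t_0\}$. We write $\Phi\equiv\Psi$ if
\[
 \Phi-\Psi=Ht^{-1/2}+o(1)\qquad(t_0\to0),
\]
where $H$ may depend on $t_0$ but is the same for both values of $t$. Two equivalent constants are equal, because the combination $2\Phi(4t_0)-\Phi(t_0)$ annihilates $t^{-1/2}$. By \eqref{E:free}, $\log\|e\|^{RS}\equiv\Lambda(t)$. We deform the inner product in three steps and show that each preserves the class of $\Lambda(t)$.

\emph{Step 1.} Normalize the chart at $p$ so that $w(p)=1$. Using a controlled cutoff equal to $1$ near the plateau, deform $g$ to $|dy|^2+g_C$. Deform the metric on $F_1$ to its value at $p$, keeping the determinant fixed. The cones and the Milnor metric do not change. The operator $\Theta$ is an insertion of order $1$, so by \eqref{E:var} and Theorem~\ref{T:local}, $\Lambda$ changes by $Ht^{-1/2}+O(t^{1/4})$. The assumption of Subsection~\ref{SS:ass} now holds.

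\emph{Step 2.} Introduce the weight $t^{-1/2}\sigma f$, $0\le\sigma\le\sigma_1$. By \eqref{E:var} and Theorem~\ref{T:local}, $\Lambda$ changes by
\[
 -t^{-1/2}\int_0^{\sigma_1}I(\sigma)\,d\sigma+O\big(t^{1/4}\sigma_1^{K+1}\big).
\]
For small $\kappa$ this is $\equiv0$.

\emph{Step 3.} Add $t^{-1/2}\sigma_2f_2$ to the weight, $0<\sigma_2\le\eps\sigma_1$. The derivative of $\Lambda$ in $\sigma_2$ is $-t^{-1/2}\Str(f_2\heat)$. Choose a controlled cutoff $\psi'(y)\psi''(z)$ supported in $U_p$ and equal to $1$ near the plateau. By Lemma~\ref{L:basic}(b),(c),
\[
 \Str(f_2\heat)=\tfrac12\sum_p\Str_{\RR^k}(\psi'\heat)\,\Str_C(\psi''r^2\heat)+O(t^\infty).
\]
The first factor is $(-1)^{\ind p}+O(t^\infty)$, and \eqref{E:gauss} applies to the second. As in Step 2, the change of $\Lambda$ is $\equiv0$.

The weight is now $T\tilde f$ with $T=\sigma_1/\sqrt t$. By Theorem~\ref{T:witten} and Lemma~\ref{L:model},
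\[
 \log\|e\|^{RS}\equiv\Lambda_X(t,T)\equiv\sum_p\Lambda_p(t,T)\equiv\sum_p(-1)^{\ind p}\an_p,
\]
since $T$ and $1/(tT)$ are multiples of $t^{-1/2}$, and $tT\to0$. The two ends are constants, so they are equal. By Lemma~\ref{L:handle}, the last sum is $\sum_Y\chi_c(Y)\an(L_Y,F)$. \hfill$\square$

\subsection{Proof of Corollary~\ref{C:main}}
The first two statements are immediate. In the third, the Hodge star gives $b_q=b_{\ell-q}$, so the second sum in \eqref{E:an} vanishes. It also identifies the coexact spectra in degrees $q$ and $\ell-1-q$. These degrees have the same parity and opposite values of $\alpha_q$. Hence
\[
 \eta_L(s)=\sum_{q,\lambda}(-1)^q\lambda^{-s/2}\cosh\big(s\operatorname{arcsinh}(\alpha_q/\sqrt\lambda)\big).
\]
The last factor equals $1+s^2\sum_{1\le j<J}c_j(s)(\alpha_q^2/\lambda)^j+O(s^2\lambda^{-J})$, with polynomials $c_j$. By Theorem~\ref{T:local}, \eqref{E:moments} holds for $Z=L$, and therefore so does \eqref{E:alpha}. Its Mellin transform shows that $\sum(-1)^q\alpha_q^{2j}\lambda^{-j-s/2}$ is regular at $s=0$. So $\eta_L'(0)$ is the derivative at $0$ of $\sum(-1)^q\lambda^{-s/2}$, which is $\log\rho^{RS}(L,F)$. \hfill$\square$

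\end{document}
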